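\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbC}{\mathbb C}
\newcommand{\D}{\mathcal D}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\title{The growth of heat invariants and the spectral determination of analyticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(M,g)$ be a closed smooth Riemannian manifold, $V$ a smooth potential and $a_N$ the heat invariants of $\Delta_g+V$. We show that $g$ and $V$ are real analytic if and only if $|a_N|\le C^{N+1}N!$. Thus, in every dimension and with no symmetry or genericity assumption, a smooth metric or potential which is isospectral to an analytic one is itself analytic. The proof rests on estimates for the heat invariants near an analytic metric which have the exact exponential rate, given by the radius of its Grauert tube. As an application, local inverse results for analytic potentials on toric manifolds become global.
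\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a closed connected $C^\infty$ Riemannian manifold of dimension $n$, $\Delta_g\ge0$ its Laplacian and $V:M\to\bbR$ a $C^\infty$ function. The spectrum of $\Delta_g+V$ determines the coefficients of the expansion
\begin{equation}
\tr e^{-t(\Delta_g+V)}\sim(4\pi t)^{-n/2}\sum_{N\ge0}a_Nt^N,\qquad t\to0^+ .
\end{equation}
We will call the pair $(g,V)$ \emph{analytic} if $M$ has a real analytic structure, compatible with its smooth structure, in which $g$ and $V$ are analytic. There is at most one such structure, since it contains the normal coordinates of $g$.

Many inverse spectral techniques recover only part of an operator. The generalized Legendre transform of Guillemin and Wang \cite{GW}, which builds on \cite{DGS}, recovers a torus invariant potential on the region swept out by the minima of the reduced potentials. Normal form methods, as in \cite{GU} and \cite{Ze}, recover Taylor series. The usual way to a global statement is to assume analyticity, and one has to assume it of \emph{both} the operators being compared. The same hypothesis appears in the work of Eskin, Ralston and Trubowitz on periodic potentials \cite{ERT}. Our aim is to show that it can be read off from the spectrum.

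\begin{theorem}\label{main}
The pair $(g,V)$ is analytic if and only if, for some constant $C$,
\begin{equation}\label{growth}
|a_N|\le C^{N+1}N!\qquad\text{for all }N .
\end{equation}
In particular, if two Schr\"odinger operators with smooth coefficients on closed manifolds are isospectral and one of them is analytic, then so is the other.
\end{theorem}

The necessity of (\ref{growth}) is known, see van den Berg, Gilkey and Kirsten \cite{BGK}, and it is the converse that is new. On the circle the spectral invariance of analyticity is due to Trubowitz \cite{Tr}, who characterized analytic potentials by the exponential decay of their spectral gaps. In higher dimensions, the heat invariants are known to control Sobolev norms one at a time \cite{Gi}, \cite{OPS}, and the heat trace is known to detect the Sobolev regularity of a potential \cite{SZ}, \cite{Sm}. Recently Greilhuber and Speciel \cite{GrS} characterized analytic metrics by the decay of the triple products of their eigenfunctions. We know of no earlier result for $n\ge2$ which deduces analyticity in general from the eigenvalues alone.

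\begin{remarks}
(1) The theorem applies to $\hbar^2\Delta_g+V$ for any single value of $\hbar$, and to the Laplacian itself.

\noindent(2) We do not treat manifolds with boundary.
\end{remarks}

To motivate the proof, consider a potential on a flat torus of volume one. The part of $a_N$ of degree $m$ in $V$ is
\[
\frac{(-1)^N}{m!\,(N-m)!}\sum_{\xi_1+\dots+\xi_m=0}\hat V(\xi_1)\cdots\hat V(\xi_m)\,\overline{Q^{N-m}} .
\]
Here $Q$ is the variance of a probability measure on the vertices of the closed polygon with sides $\xi_i$, and the bar is the average over all such measures. For $m=2$ this has a sign, and it is a multiple of $\|\nabla^{N-2}V\|^2$. A closed curve of length $\Lambda$ lies in a ball of radius $\Lambda/4$, so
\[
\sqrt Q\le\tfrac14\sum|\xi_i| ,
\]
and the bound is attained when $m=2$. Hence the exponential weight on $\hat V$ which the quadratic term controls is just the weight needed to control the other terms. One can then hope to argue by induction on $N$, in the spirit of \cite{FT}. However, there is no room for an error of size $(1+c)^N$. On a curved manifold, freezing coefficients or commuting derivatives produces errors of exactly this size.

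We will avoid these errors by working along complexified geodesics. In \S2 we introduce the analytic operators with which $\Delta_g+V$ will be compared, and in \S3 we estimate their Hadamard coefficients. The idea there is that, by the Gauss lemma, curvature enters only through infinitesimal rotations, and these commute with the flat heat semigroup. In \S4 we bound all the derivatives of the functional $a_N$ from above, and in \S5 we bound its second derivative from below, at the same exponential rate. Both bounds lose a power of $N$. In \S6 we overcome this loss by an iteration of Nash--Moser type and prove theorem \ref{main}. Finally, in \S7 we return to the inverse problems of \cite{GW}.

\section{Analytic backgrounds and their Grauert tubes}

Embed $M$ as an analytic submanifold of some $\bbR^{\bar n}$, with induced metric $\bar g<g$ and induced measure $dx$. Let $E_\alpha$ be the $\bar g$-gradients of the coordinate functions. To a pair $u=(h,p)$, where $h$ is a function with values in symmetric $\bar n\times\bar n$ matrices and $p$ is a scalar function, we attach the operator
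\[
B_u=\sum E_\alpha^*h^{\alpha\beta}E_\beta+p\qquad\text{on }L^2(M,dx).
\]
Its principal symbol is the tangential part, $h^\top$, of $h$. The operator $\Delta_g+V$ is unitarily equivalent to $B_H$ with $H=(G,q)$, where $G=G^\top=g^{-1}$ and $q-V$ is an analytic expression in $g$ and its derivatives. So $(g,V)$ is analytic if $H$ is. We write $a_N(H)$ for the heat invariants of $B_H$, and we set
\[
\D h=\big(\operatorname{div}_{\bar g}h^\top,\ d(h-h^\top)\big).
\]

\begin{lemma}\label{gauge}
After pulling back $(g,V)$ by a diffeomorphism close to the identity we can assume that $\D G$ is analytic.
\end{lemma}

\begin{proof}
For large $k$, $\Phi(\varphi)=\operatorname{div}_{\bar g}(\varphi^*g)^{-1}$ is a smooth map from $H^{k+2}$ diffeomorphisms to $H^k$ vector fields. Up to sign, its linearization has the invertible symbol $W\mapsto G(\xi,\xi)W+\xi(W)G\xi$, so it is Fredholm. Choose a finite dimensional space of analytic vector fields, $Z$, complementary to its range. Then $(\varphi,W)\mapsto\Phi(\varphi)+W$, $W\in Z$, is a submersion at $(\mathrm{id},0)$. Analytic fields are dense, so $\Phi(\varphi)$ is analytic for some $\varphi$ near the identity. This $\varphi$ is smooth by elliptic regularity.
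\end{proof}

We will often \emph{dilate}: multiply the embedding by a number $\ell\ge1$, keep $G$, and divide $q$ by $\ell^2$. This multiplies $a_N$ by $\ell^{n-2N}$. From now on $\ell$ denotes the total dilation made so far. For large $\ell$ the complexification of $M$ in $\bbC^{\bar n}$ contains the neighborhood, $\mathcal U$, of radius $10$ of $M$.

We fix in turn a large integer $\nu$ depending on $n$, a small number $\eta$, and a large integer $N_0$. The letters $c,C$ denote positive constants which may depend on $\nu$, on $H$ and on the original embedding, but on nothing else. We always assume $\ell\ge1/\eta$.

Let $H_0=(G_0,q_0)$ be a pair of smooth functions on $\mathcal U$, real on $M$, such that
\begin{equation}\label{flat}
\sup_M|G_0-G|+\|dG_0\|_{C^\nu(\mathcal U)}+\|q_0\|_{C^\nu(\mathcal U)}\le\eta .
\end{equation}
Let $g_0$ be the inverse of $G_0^\top$, and form its Christoffel symbols with the derivatives $\partial/\partial z$. The geodesic equation defines $\exp_xy$ for $x\in M$ and $y\in T_xM\otimes\bbC$ with $|y|\le3$, where $|y|$ is the Hermitian norm given by $g_0$. On the unit scale this map is $O(\eta)$-close to $x+y$ in $C^\nu$. So we can define a function $\varrho$, and the Grauert tubes $M_\rho$ of \cite{GS} and \cite{LS}, by
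\[
\varrho(\exp_xiv)=|v|\quad(v\text{ real}),\qquad M_\rho=\{\varrho<\rho\}.
\]
We will say that $H_0$ is a \emph{background} if it satisfies (\ref{flat}) and is holomorphic on its own tube $M_1$. Until \S6 we fix a background.

\begin{lemma}\label{tube}
On $M_1\setminus M$ one has $g_0^{-1}(\partial\varrho,\partial\varrho)=-\frac14$. Moreover $\varrho(\exp_xy)\le|y|$ for $|y|<1$, so $\exp_x$ is holomorphic on the complex unit ball.
\end{lemma}

\begin{proof}
Let $z(t)=\exp_xty$. At $y=iv$, $|v|<1$, this path lies in $M_1$, so the first variation formula holds:
\[
g_0(\dot z,dz)|_{t=1}=g_0(y,dx)+\tfrac12\,d\,g_0(y,y).
\]
Varying $x$ and $v$ and taking real parts gives $\partial\varrho^2=-g_0(\dot z,\cdot)$. Since $g_0(\dot z,\dot z)=-\varrho^2$, this proves the first claim. Now fix $x$ and let $F(y)=\varrho^2(\exp_xy)$. The same formula gives $dF=-2\operatorname{Re}g_0(y,dy)$ at $y=iv$, which vanishes on real vectors. As $F$ is $O(\eta)$-close to $|\operatorname{Im}y|^2$ in $C^2$, we get $F(a+iv)\le|v|^2+C\eta|a|^2\le|a+iv|^2$.
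\end{proof}

For $\rho<1$ we set
\[
|f|_{x,\rho}=\sup_{|y|\le\rho}|f(\exp_xy)|,\qquad|u|_{x,\rho}=|h|_{x,\rho}+\rho^2|p|_{x,\rho}.
\]
We denote by $|\cdot|_{2,\rho}$ and $|\cdot|_{\infty,\rho}$ the $L^2$ and $L^\infty$ norms of these functions of $x$. Let $P$ be the square root of $\sum E^*_\alpha G_0^{\alpha\beta}E_\beta$. It acts on matrices entry by entry. We will need a uniform version of a theorem of Boutet de Monvel \cite{Bo}.

\begin{lemma}\label{band}
If the $P$-spectrum of $f$ lies in $[0,\xi]$, then $f$ is holomorphic on $M_1$. If also $L\ge2$, $\rho\le1-1/L$ and $\rho\xi\le L$, then
\[
|f|_{2,\rho}+\rho^{n/2}|f|_{\infty,\rho}\le L^Ce^{\rho\xi}\|f\|_{L^2}.
\]
\end{lemma}

\begin{proof}
Zerner's theorem \cite[Theorem 9.4.7]{Ho} says that a holomorphic solution of a holomorphic linear equation extends across any non-characteristic real hypersurface. By lemma \ref{tube}, the eigenfunctions of $P$ therefore extend to $M_1$.

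Rescale so that $\rho(1+1/L)$ becomes $1$. We can assume $\xi\ge1$. For $f$ holomorphic and $\psi=F(\varrho)$ compactly supported, integration by parts on the tube gives
\begin{equation}\label{carl}
\int\psi\,\bar f\,P^2f=\int\psi\,P^2|f|^2=\int\Big(\tfrac14F''+O\big(|F'|/\varrho+F\big)\Big)|f|^2 .
\end{equation}
Take $F=(1-\varrho)_+^2\varrho^{-b}e^{-2\xi\varrho}$ for $\varrho\ge c/\xi$. Continue it to a non-increasing function, constant near $0$, with $C^2$ norm at most $L^C$. For $c/\xi\le\varrho<1$,
\[
-\frac{F'}F=2\xi+\frac b\varrho+\frac2{1-\varrho},\qquad\frac{F''}F\ge\Big(\frac{F'}F\Big)^2-\frac2{(1-\varrho)^2}.
\]
So if $b$ is a large constant, the real part of the bracket in (\ref{carl}) is at least $(\xi^2+1)F$ there. Next, $\int_{\varrho<c/\xi}|f|^2\le C\|f\|^2$, by interior analytic estimates at scale $1/\xi$ for the solution $\cosh(sP)f$ of the elliptic equation $\partial_s^2=P^2$.

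Let $\mathfrak m$ be the maximum of $\int\psi|f|^2$ over unit vectors with spectrum in $[0,\xi]$, and take a maximizer. By Cauchy--Schwarz the left side of (\ref{carl}) has modulus at most $\xi^2\mathfrak m$. Hence $(\xi^2+1)\mathfrak m-L^C\le\xi^2\mathfrak m$, i.e.\ $\mathfrak m\le L^C$. The lemma now follows from the mean value inequality on balls of radius $c/L$ and lemma \ref{tube}.
\end{proof}

\section{The Hadamard coefficients along a complex geodesic}

Let $A=\sum_{k\ge0}t^kA_k(\mu,\tau)$ be a formal power series in $t,\mu,\tau$. Give $t$ weight two and $\mu,\tau$ weight one, and let $t^kA_k^w$ be the part of $t^kA_k$ of weight $w$. Let $[A]_w$ be the least constant such that, for all $k$,
\begin{equation}\label{class}
|A_k^w(\mu,\tau)|\le[A]_w\,\frac{k!}{(z^2-|\tau|^2)^k}\qquad\text{whenever }|\tau|<z\le1-|\mu| ,
\end{equation}
and put $\|A\|=\sum(1+w)^6[A]_w$. Then $\|AA'\|\le3\|A\|\|A'\|$, and replacing $t$ by $st$, $0\le s\le1$, does not increase the norm. We will also use the following elementary fact. If a function is holomorphic on a circled convex domain and has $j$ bounded derivatives there, then its homogeneous part of degree $w$ is $O(w^{-j})$.

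Consider an operator $-\partial_ag^{ab}\partial_b+q$ with holomorphic, not necessarily real, coefficients on the unit ball of $\bbC^n$. Assume that
\begin{equation}\label{normal}
g^{ab}(y)y_b=y_a,\qquad\|g-I\|_{C^{\nu-3}}+\|q\|_{C^{\nu-3}}\le C\eta .
\end{equation}
Write its formal heat kernel as
\[
K_t(x,y)=(4\pi t)^{-n/2}e^{-d^2(x,y)/4t}\,U(t;x,y),\qquad U=\sum t^kU_k .
\]

\begin{proposition}\label{had}
Let $e$ be a real unit vector and $|\alpha|\le4$. The series obtained by evaluating $\partial^\alpha_{x,y}(U-1)$ at $x=(\mu-\tau)e$, $y=(\mu+\tau)e$ satisfies $[\,\cdot\,]_w\le C\eta(1+w)^{-8}$.
\end{proposition}

\begin{proof}
\emph{Step 1.} Let $g_w$ be the part of $g-I$ of degree $w$. Differentiating $g_w^{ab}y_b=0$ gives
\[
w(w+1)g_w^{ab}=y_cy_d\big(\partial_c\partial_dg_w^{ab}+\partial_a\partial_bg_w^{cd}-\partial_a\partial_dg_w^{cb}-\partial_c\partial_bg_w^{ad}\big).
\]
The bracket is skew in $(a,c)$ and in $(b,d)$. So if $\Omega_i$ are the generators of rotations, our operator is
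\[
\Delta_{\bbR^n}-\sum_{w\ge2}\Big(\sum_{i,j}\Omega_ib_w^{ij}\Omega_j+b_w\Big).
\]
The $b$'s are homogeneous polynomials of degree $w-2$, bounded by $C\eta w^{5-\nu}$ on the unit ball.

\emph{Step 2.} Let $K^0$ be the flat heat kernel, and expand $\tilde U=K/K^0$ by Duhamel's formula. This is a formal series graded by weight, in which negative powers of $t$ occur. Consider a term with $m\ge1$ factors $b_1,\dots,b_m$, of weights $w_1+\dots+w_m=w$.

Write each $\Omega$ as the derivative at angle zero of a one-parameter group of rotations. Rotations commute with $K^0$, so they can all be moved to the right. Our term is then the mixed derivative at zero, in at most $2m$ angles, of
\begin{equation}\label{bridge}
t^me^{x\cdot(Oy-y)/2t}\int_{0<s_1<\dots<s_m<1}\mathbb E\prod_ib_i(O_i\omega_i)\,ds .
\end{equation}
Here $O$ and the $O_i$ are products of these rotations or their inverses, and
\[
\omega_i=(1-s_i)x+s_iOy+\sqrt{2ts_i(1-s_i)}\,Z_i
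\]
is the Brownian bridge, each $Z_i$ being a standard real Gaussian vector. The function (\ref{bridge}) is entire in $x$, $y$ and the angles, and holomorphic in $t\ne0$.

\emph{Step 3.} Fix $\mu,\tau,z$ as in (\ref{class}), and put
\[
D=z^2-|\tau|^2,\qquad T=2z/w,\qquad\beta=\sqrt{mT}\le1 .
\]
Let $|t|=T$, let the angles be complex of modulus $\sqrt{T/m}$, and let $x$ and $y$ be within distance $T$ of $(\mu-\tau)e$ and $(\mu+\tau)e$.

Each of $O$, $O_i$, $O_iO$ is of the form $I+S+O(\beta^2)$, with $S$ skew-symmetric and $|S|\le C\beta$. For real $v$ the vector $Sv$ is orthogonal to $v$. Hence these matrices increase the Hermitian norm of a real vector by a factor of only $1+C\beta^2$. For the same reason the exponential in (\ref{bridge}) is at most $e^{Cm}$ in modulus. With $\delta_i=2s_i-1$ and $\Gamma_i=|Z_i|^2/2$ we get
\begin{align*}
|O_i\omega_i|&\le e^{C\beta^2}\Big(|\mu|+|\tau|\sqrt{\delta_i^2+C\beta^2}+\sqrt{(1-\delta_i^2)T\Gamma_i}\Big)+CT\\
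&\le e^{C\beta^2}\Big(|\mu|+\sqrt{|\tau|^2+T\Gamma_i}+CT\Big)\le\exp\Big(C\beta^2+\frac{T\Gamma_i-D}{2z}\Big).
\end{align*}
The last step uses $\sqrt a\le z+(a-z^2)/2z$ and $|\mu|+z\le1$.

The total degree of the $b_i$ is $w-2m$. We have $\beta^2w\le2m$ and $\mathbb Ee^{(1-2m/w)\Gamma_i}\le w^{n/2}$. So H\"older's inequality gives
\[
\Big|\mathbb E\prod b_i(O_i\omega_i)\Big|\le w^{n/2}e^{-D/T}\prod C\eta w_i^{5-\nu}.
\]
Now apply Cauchy's inequalities. The derivatives in the angles cost $(m/T)^m$, and $t^m\int ds$ contributes $T^m/m!$. Taking the coefficient of $t^k$, $k\ge0$, costs $T^{-k}$, and $T^{-k}e^{-D/T}\le k!D^{-k}$. The derivative $\partial^\alpha$ costs $CT^{-4}$. Summing over all terms and using $w\le\prod w_i$, we obtain
\begin{equation}\label{tilde}
|\partial^\alpha\tilde U_k^w|\le C\eta\,w^{7+n/2-\nu}(w/z)^4\,k!\,D^{-k},\qquad w\ge2,\ k\ge0 .
\end{equation}

\emph{Step 4.} We have $U=e^{\psi/t}\tilde U$ with $4\psi=d^2(x,y)-(x-y)^2$. By (\ref{normal}), $\psi$ and $d\psi$ vanish when $x$ and $y$ lie on the complex line through $e$. So at such points $\partial^\alpha U_k$ is a sum of derivatives of $\tilde U_{k+j}$, $0\le j\le2$, each multiplied by $j$ derivatives of $\psi$. The derivatives of $\psi$ are found by differentiating the geodesic equation along this line. They are thus holomorphic for $|\mu|+|\tau|<1$, and those of order at most $\nu-5$ are $O(\eta)$.

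It remains to remove the factor $z^{-4}D^{-2}$. To prove (\ref{class}) in weight $w$, replace $z$ by $z+1/(w+1)$ and divide $\mu,\tau,z$ by $1+1/(w+1)$. By homogeneity this costs a bounded factor, and afterwards $z^{-4}D^{-2}\le C(1+w)^8$. All the losses are now powers of $1+w$ which do not depend on $\nu$, and we choose $\nu$ large enough to absorb them.
\end{proof}

Let $SM$ be the unit sphere bundle of $g_0$, whose points we view as geodesics $\gamma$. Let $d\gamma$ be the Liouville measure, with fibers of mass one, and let $X$ be the geodesic vector field. A function of $(x,y)$ defined near the diagonal gives a series for each $\gamma$ when we set
\begin{equation}\label{points}
x=\gamma(\mu-\tau),\qquad y=\gamma(\mu+\tau).
\end{equation}
This family of series satisfies $XA=\partial_\mu A$. We will call any family with this property an \emph{amplitude}, and take the supremum over $\gamma$ in the definition of $[A]_w$. The constant term of $A$ is a function, $A^0$, on $SM$.

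From now on $K$ and $U$ refer to $B_{H_0}$ (or to $P^2$) and to the measure $dx$. By lemma \ref{tube}, these operators satisfy (\ref{normal}) in normal coordinates at $\gamma(0)$, after conjugation by a nearly constant holomorphic function. Hence proposition \ref{had} shows that $U-U^0$, and the derivatives of $U$ of orders one to four along the $E_\alpha$, are amplitudes of norm $O(\eta)$.

Let $\Psi=d^2/4=\tau^2$. Its first derivatives are of the form $\tau A$, and its second derivatives of the form $A$, with $\|A-A^0\|=O(\eta)$. Its third and fourth derivatives have norm $O(\eta)$.

Finally, let $\langle\cdot\rangle_\sigma$ be the operation which sets $\mu=0$, drops the odd powers of $\tau$, and replaces $\tau^{2f}$ by $(n/2)_f\sigma^f$. Here $(a)_f=a(a+1)\cdots(a+f-1)$. In the coordinates $(\gamma,\tau)$, Laplace's method reads
\begin{equation}\label{laplace}
(4\pi\sigma)^{-n/2}\iint e^{-\Psi/\sigma}F\,dx\,dy\sim\int_{SM}\langle JF\rangle_\sigma\,d\gamma ,
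\end{equation}
where the Jacobian $J(x,y)$ satisfies $c\le J^0\le C$ and $\|J-J^0\|=O(\eta)$.

\section{Upper bounds for the variations of the heat invariants}

The integrand of $a_N$ is a polynomial in the derivatives of the coefficients and in $(\det g)^{1/2}$. So when $h$ is uniformly small there is a convergent expansion
\begin{equation}\label{taylor}
a_N(H_0+u)=\sum_{m\ge0}T_m(u,\dots,u),
\end{equation}
in which the $T_m$ are symmetric multilinear forms, continuous on $C^\infty$.

\begin{proposition}\label{upper}
For $N\ge N_0$, $m\ge1$ and $0<\rho'\le\rho<1$,
\begin{equation}\label{multi}
|T_m(u_1,\dots,u_m)|\le\frac{N^{Cm}N!}{(4\rho\rho')^N}\,\frac{\rho'}\rho\int_M|u_1|_{x,\rho'}\prod_{i\ge2}|u_i|_{x,\rho}\,dx .
\end{equation}
Moreover $|a_N(H_0)|\le N^C4^{-N}N!\operatorname{Vol}(M)$.
\end{proposition}

\begin{proof}
We first derive a formula for the differential of $a_N$. Let $t_1=st$, $t_2=(1-s)t$ and $\sigma=s(1-s)t$. For every $s\in(0,1)$, the variation of the heat trace in the direction $u$ is
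\[
-t\iint\big(h(x)(d_xK_{t_1},d_xK_{t_2})+p(x)K_{t_1}K_{t_2}\big)\,dx\,dy .
\]
Write $(d_xK_t,K_t)=(4\pi t)^{-n/2}e^{-\Psi/t}\,t^{-1}A(t)$, so that $\|A\|\le C$. Let $I_{jkf}$ be the coefficient of $\tau^{2f}$ in $\int_{SM}J\,u(x)(A_j,A_k)\,d\gamma$ at $\mu=0$. By (\ref{laplace}),
\[
da_N(u)=-\sum_{j+k+f=N+1}s^{N-k}(1-s)^{N-j}(n/2)_f\,I_{jkf}.
\]
The left side does not depend on $s$. Dividing by $(s(1-s))^{N+1}$ and taking the residue at $s=0$, we get
\begin{equation}\label{residue}
\binom{2N}Nda_N(u)=-\sum_{j+k+f=N+1}\binom{j+k}k(n/2)_f\,I_{jkf}.
\end{equation}
Since $d\gamma$ is invariant under the geodesic flow, we are free to compute $I_{jkf}$ with $\mu=\theta\tau$ in (\ref{points}). We take $\theta=(\rho-\rho')/(\rho+\rho')$. This expresses $da_N(u)$ as the integral over $M$ of a density, $F_x(u)$, where now $x=\gamma(0)$.

Rescale so that $\rho=1$, and let $z=(1+\rho')/2$. If $|\tau|<z$, then $|\mu|+z\le1$ and $|\mu-\tau|\le\rho'$. Apply (\ref{class}) and Cauchy's inequality on the circle $|\tau|^2=z^2f/(N+1)$, passing to the limit when $f$ is $0$ or $N+1$. We find that the density of $I_{jkf}$ is at most
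\[
C\,j!\,k!\,\frac{(N+1)^{N+1}}{(j+k)^{j+k}f^f}\,z^{-2N}\big(|h|_{x,\rho'}+|p|_{x,\rho'}\big).
\]
Insert this in (\ref{residue}), use Stirling's formula, and undo the scaling:
\begin{equation}\label{density}
|F_x(u)|\le\frac{N^CN!}{(\rho+\rho')^{2N}}\Big(\frac\rho{\rho'}\Big)^2|u|_{x,\rho'}\le\frac{N^CN!}{(4\rho\rho')^N}\,\frac{\rho'}\rho\,|u|_{x,\rho'} .
\end{equation}
The second inequality holds because $4\rho\rho'/(\rho+\rho')^2\le\min(1,4\rho'/\rho)$.

The same construction at $H_0+v$, for $v$ real and small, gives a density $F_x(v;u)$. We compute it in the normal coordinates of $H_0+v$ at $x$, using an orthonormal frame which depends holomorphically on $v(x)$. It is then a holomorphic function of a finite jet of $v$ at $x$.

Now let $v$ be complex, with $|v|_{x,\rho}\le N^{-C}$. On the ball of radius $\rho(1-1/N)$, rescaled to unit size, $v$ is $O(N^{-2})$ in $C^{\nu+1}$. So on the ball of radius $\rho(1-2/N)$ the new normal coordinates are defined, differ from the old ones by $O(N^{-2}|y|)$, and satisfy (\ref{normal}) after rescaling. Proposition \ref{had} allows complex coefficients, and shrinking both radii by the factor $1-2/N$ costs only a constant. Hence (\ref{density}) holds for $F_x(v;u)$.

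Finally, $m!\,T_m(u_1,\dots,u_m)$ is the integral of $\partial_{z_2}\cdots\partial_{z_m}F_x(\sum z_iu_i;u_1)$ at $z=0$. Cauchy's inequality with $|z_i|=N^{-C}/(m|u_i|_{x,\rho})$ gives (\ref{multi}). The last assertion follows from $da_{N+1}(0,1)=-a_N$ on letting $\rho=\rho'$ tend to $1$.
\end{proof}

If $(g,V)$ is analytic and the embedding is analytic for its structure, then $H$ is itself a background after dilation. So we have recovered the necessity of (\ref{growth}).

\section{A lower bound for the second variation}

We regard functions on $M$ as elements of $L^2(SM)$ and set
\[
\tn f_N=\max_{0\le l\le N}N^{N-l}\|X^lf\|=\max\big(\|X^Nf\|,\,N^N\|f\|\big).
\]
The two expressions agree because $X$ is skew-adjoint, so that $\|X^lf\|$ is log-convex in $l$. We keep the notation $\sigma=s(1-s)t$, and put
\[
\delta=2s-1,\qquad\bar s=\max(s,1-s),\qquad c_N=\frac{(n/2)_N}{(2N)!}\asymp\frac{(N+1)^{(n-1)/2}}{4^NN!}.
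\]

\begin{lemma}\label{form}
Let $A$ be an amplitude, $f,f'\in C^\infty(M)$ and $0\le j\le2$. The coefficient of $t^N$ in
\[
\int_{SM}\Big\langle\Big(\frac{\tau^2}{N\sigma}\Big)^jA(\bar st)\,f(x)f'(y)\Big\rangle_\sigma d\gamma
\]
is $(-1)^Nc_N(1-\delta^2)^N\int A^0\,X^Nf\,X^Nf'\,d\gamma$, up to an error of at most
\[
Cc_Ne^{-N\delta^2/6}\big(\|A-A^0\|+N^{-1}\|A\|\big)\tn f_N\tn{f'}_N .
\]
\end{lemma}

\begin{proof}
Normalize $\tn f_N=\tn{f'}_N=1$. Let $a(\gamma)$ be the coefficient of $t^k\tau^d\mu^0$ in $A$, and let $w=2k+d\le2N$ and $\Lambda=2N-w$. Its contribution is
\begin{equation}\label{contr}
\frac{(n/2)_{N-k+j}}{N^j}\,\bar s^k\big(s(1-s)\big)^{N-k}\,\Sigma,\qquad\Sigma=\sum_{l+l'=\Lambda}\frac{(-1)^l}{l!\,l'!}\int a\,X^lf\,X^{l'}f' .
\end{equation}
Note that $X^ia/i!$ is the coefficient of $t^k\tau^d\mu^i$ in $A$.

Suppose first that $w=0$. Integrate by parts until each of $f,f'$ carries at most $N$ derivatives. The terms in which $a$ is not differentiated give the stated main term, up to a factor $1+O(1/N)$. Since $|X^ia|\le i![A]_i$, the remaining terms in each integral add up to at most $\sum_{i\ge1}\binom Nii!N^{-i}[A]_i\le\|A-A^0\|$.

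Now let $w\ge1$, and put $\epsilon_w=\sup_{w'\ge w}(1+w')^2[A]_{w'}$. Apply Cauchy's inequality to (\ref{class}) with $|\mu|=i/(w+i)$, $z=1-|\mu|$ and $|\tau|^2=z^2(1-k/N)$. This gives
\[
|X^ia|\le\epsilon_w\,b\,(w)_i,\qquad b=k!\,(N/k)^k(1-k/N)^{-d/2}.
\]
If $l,l'\le N$, the integral in $\Sigma$ is at most $\epsilon_wbN^{-w}$. If $l=N+e$ with $0<e\le N-w$, we integrate by parts $e$ times. We get the same bound multiplied by
\[
\sum_i\binom ei\frac{(w)_i}{N^i}\le\Big(1-\frac eN\Big)^{-w}\le\exp\Big(\frac{we}N+\frac{e^2}{2N}\Big).
\]
For such $l$ we have $N<\Lambda\le2N$ and $l-\Lambda/2=e+w/2$. So the Gaussian bound for binomial coefficients gives $\binom\Lambda l\le C2^\Lambda N^{-1/2}\exp(-(e^2+we)/N)$. The case $l'>N$ is symmetric. Summing over $l$,
\[
|\Sigma|\le C\epsilon_wb\,N^{-w}\frac{2^\Lambda}{\Lambda!}\le C\epsilon_w\frac{4^{N-k}}{(2N-2k)!}\,\frac{k!}{(Nk)^k}.
\]
Since $c_{N-k}\le C4^kc_NN!/(N-k)!$, the modulus of (\ref{contr}) is at most
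\[
C\epsilon_wc_N\sqrt{k+1}\ \big(2(1+|\delta|)\exp(-1)\big)^k\ \frac{N!}{N^N}\,\frac{(N(1-\delta^2))^{N-k}}{(N-k)!}.
\]
By Stirling's formula, the product of the last two fractions is at most $C\sqrt{k+1}\exp(-N\delta^2)$. Also
\[
\log2-1+\log(1+|\delta|)\le|\delta|-\tfrac3{10}\le\tfrac56\delta^2 .
\]
Thus (\ref{contr}) is at most $C(1+w)\epsilon_wc_N\exp(-N\delta^2/6)$. Now sum over $k$ and $d$, using $\epsilon_w\le(1+w)^{-4}\|A-A^0\|$.
\end{proof}

Let $\D(\gamma)$ be the principal symbol of $\D$ at the unit covector dual to $\dot\gamma(0)$, and write $E^*E^*h=\sum E_\beta^*E_\alpha^*h^{\alpha\beta}$.

\begin{lemma}\label{single}
For $N\ge N_0$,
\begin{gather}
\|P^Nf\|\le N^C\tn f_N,\qquad\|P^{N-2}E^*E^*h\|\le N^C\tn h_N,\label{PX}\\
\|\D(\gamma)X^Nh\|^2\le C\tn{\D h}_{N-1}^2+C(\eta+N^{-1})\tn h_N^2 .\label{DX}
\end{gather}
\end{lemma}

\begin{proof}
Take $s=\frac12$, so that $\sigma=t/4$. Let $\mathcal E$ be one of the operators $1$, $\D$, $E^*E^*$, and let $i$ be its order. The coefficient of $t^N$ in $\sigma^i(e^{-\sigma P^2}\mathcal Ef,\mathcal Ef)$ has modulus $4^{-N}\|P^{N-i}\mathcal Ef\|^2/(N-i)!$. Move both copies of $\mathcal E$ onto the heat kernel and use (\ref{laplace}). This produces terms $(\tau^2/\sigma)^jA$ with $0\le j\le i$ and $\|A\|\le C$, so lemma \ref{form} gives (\ref{PX}).

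When $\mathcal E=\D$, the term with $j=1$ comes from the two first derivatives of $\Psi$. So the modulus of the coefficient is at least
\[
Nc_N\big(c\|\D(\gamma)X^Nh\|^2-C(\eta+N^{-1})\tn h_N^2\big).
\]
On the other hand, lemma \ref{form} applied directly to $\D h$, with $N-1$ in place of $N$, bounds it by $Cc_{N-1}\tn{\D h}_{N-1}^2$. As $c_{N-1}\le CNc_N$, this proves (\ref{DX}).
\end{proof}

For $u=(h,p)$ let $\|u\|_j=\|P^jh\|+\|P^{\max(j-2,0)}p\|$.

\begin{proposition}\label{lower}
For $N\ge N_0$ and every smooth real $u$,
\[
\|u\|_N^2\le N^C\Big(4^NN!\,|T_2(u,u)|+\|X^{N-1}\D h\|^2+N^{2N}\big(\|h\|_{H^1}^2+\|p\|^2\big)\Big).
\]
\end{proposition}

\begin{proof}
By Duhamel's formula $T_2(u,u)=\frac12\int_0^1\mathcal T(s)\,ds$, where $\mathcal T(s)$ is the coefficient of $t^N$ in
\begin{equation}\label{hess}
(4\pi t)^{n/2}t^2\tr\big(B_ue^{-t_1B_{H_0}}B_ue^{-t_2B_{H_0}}\big).
\end{equation}
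Each derivative in $s$ produces a factor $t$ and a commutator with $B_{H_0}$. So the $l$th derivative of (\ref{hess}) is $O(t^{l/2})$, uniformly in $s$, and $\mathcal T$ is a polynomial of degree at most $2N$.

Let $E^\pm_\alpha$ act on a product $K_{t_1}K_{t_2}$ as the sum, or the difference, of the derivatives of the two factors. Define $\phi$ by
\begin{equation}\label{phi}
N^{-1}(P^2+1)\phi=p+\tfrac14E^*E^*h .
\end{equation}
We have $4h(dK_{t_1},dK_{t_2})=\sum h^{\alpha\beta}(E^+_\alpha E^+_\beta-E^-_\alpha E^-_\beta)K_{t_1}K_{t_2}$. Integrating by parts, the trace in (\ref{hess}) becomes $\iint\mathcal V_x\mathcal V_y(K_{t_1}K_{t_2})\,dx\,dy$, where
\[
\mathcal V=-\tfrac14\sum h^{\alpha\beta}E^-_\alpha E^-_\beta+N^{-1}\phi\,(P^2+1)
\]
and $P^2$ acts on the whole product.

Distribute the derivatives, of which there are at most four, by Leibniz' rule. Those that fall on the exponentials are grouped in blocks. Each block gives a derivative of $\Psi$ multiplied, up to sign, by
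\[
t_1^{-1}+t_2^{-1}=1/\sigma\qquad\text{or}\qquad t_1^{-1}-t_2^{-1}=-\delta/\sigma .
\]
A block consisting of a single derivative carries a factor $\tau$, and also a factor $\delta$ or $N^{-1/2}$. If there are $k$ blocks, $a$ of which are single, then $2k-a\le4$. So, counting the factor $t^2$, every term has the form
\begin{equation}\label{terms}
\frac{(1+\sqrt N|\delta|)^{2j}}{s^2(1-s)^2}\Big(\frac{\tau^2}{N\sigma}\Big)^jA(\bar st),\qquad j=\max(k-2,0),\quad\|A\|\le C .
\end{equation}
Moreover $\|A\|=O(\eta+N^{-1})$, unless there are four derivatives and they all lie in blocks of size one or two. In that case $a=2j$, and $A$ is within $O(\eta)$ of the constant amplitude that one gets in Euclidean space with the coefficients frozen at $\gamma(0)$.

Let $\mathcal N=\tn h_N^2+\tn\phi_N^2$. By lemma \ref{form}, $|\mathcal T|\le Cc_N\mathcal N$ on $[N^{-2},1-N^{-2}]$. By Chebyshev's inequality for polynomials of degree $2N$, the same holds on $[0,1]$. So the two end intervals contribute $O(N^{-2}c_N\mathcal N)$. On the middle interval, the errors in lemma \ref{form} and the small terms in (\ref{terms}) integrate to $O((\eta+N^{-1})N^{-1/2}c_N\mathcal N)$.

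It remains to compute the Euclidean terms as $N\to\infty$. According to lemma \ref{form} we replace $\tau^2/\sigma$ by $N$, and $(h,\phi)$ by $(X^Nh,X^N\phi)$. The variable $\zeta=\sqrt N\delta$ has the limiting weight $e^{-\zeta^2}$. Let $e=\dot\gamma$. Then
\[
e^{v\cdot\partial_x^-}K_{t_1}K_{t_2}=K_{t_1}K_{t_2}\exp\Big(-\frac{\delta\tau}\sigma\,v\cdot e-\frac{v\cdot v}{4\sigma}\Big),\qquad\partial_y^-=-\partial_x^- .
\]
So $\partial_x^-$ acts as multiplication by $\sigma^{-1/2}(iZ-\zeta e)$, followed by an average over $Z\in\bbR^n$ with weight $e^{-|Z|^2}$. The component of $iZ-\zeta e$ along $e$ is a rotation invariant complex Gaussian, so its positive powers have mean zero. Thus only $Z_\perp$, the part of $Z$ orthogonal to $e$, survives. The operator $N^{-1}P^2$ acts in the limit as $-1/\sigma$, since its derivatives leave a spare factor $N^{-1/2}$ unless they form single blocks. Hence $\mathcal V$ acts as $\sigma^{-1}(\frac14h(Z_\perp,Z_\perp)-\phi)$, and
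\begin{equation}\label{symbol}
T_2(u,u)=4(-1)^N\sqrt{\frac\pi N}\;c_N\Big(\int_{SM}\mathcal A(X^Nh,X^N\phi)\,d\gamma+\big(O(\eta)+o(1)\big)\mathcal N\Big).
\end{equation}
Here the $o(1)$ is uniform in $u$ and in the background, and
\[
\mathcal A(h,\phi)=\mathbb E\big(\tfrac14h(Z_\perp,Z_\perp)-\phi\big)^2=\tfrac1{32}|h_\perp|^2+\big(\tfrac18\tr h_\perp-\phi\big)^2,
\]
with $h_\perp$ the restriction of $h^\top$ to the covectors orthogonal to $e$.

The kernel of $\D(\gamma)$ consists of the tangential matrices with $h(e,\cdot)=0$. Therefore $\mathcal A(h,\phi)+|\D(\gamma)h|^2\ge c(|h|^2+\phi^2)$. If $\eta$ is small and $N_0$ is large, (\ref{symbol}) and (\ref{DX}) now give
\[
\mathcal N\le C\sqrt N\,c_N^{-1}|T_2(u,u)|+C\tn{\D h}_{N-1}^2+CN^{2N}\big(\|h\|^2+\|\phi\|^2\big).
\]
Finally $\|\phi\|\le CN(\|h\|+\|p\|)$ by (\ref{phi}), and $\|u\|_N^2\le N^C\mathcal N$ by (\ref{phi}) and (\ref{PX}).
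\end{proof}

For a flat background and fixed $N$, the definiteness of the second variation modulo diffeomorphisms follows from Gilkey's formula for the leading terms \cite{Gi}. What matters here is the uniformity in $N$ on a curved background.

\section{The iteration}

We now assume (\ref{growth}), and that $\D G$ is analytic. We take $\ell$ so large that $\D G$ is holomorphic and bounded by $1$ on $\mathcal U$. Let $L$ be an integer and $r$ a number such that
\begin{equation}\label{Lr}
\operatorname{Vol}(M)\le L,\qquad|a_N(H)|\le L\,4^{-N}N!\ \text{ for all }N,\qquad\frac1L\le r\le1-\frac2L .
\end{equation}
For large $\ell$, the first two conditions hold as soon as $L\ge C\ell^n$. Given a background $H_0$, put
\[
u=H-H_0,\qquad Y_j=\frac{r^j}{j!}\|u\|_j,\qquad\Theta=\sqrt r\,e^{1-\sqrt r}<1,\qquad\epsilon=L^{-C_*}.
\]
Here $C_*$ is a large constant, on which the other constants will not depend.

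\begin{proposition}\label{step}
Suppose that $N_0\le N\le L$ and $\Theta^N\le\epsilon^3$. If $Y_j\le\epsilon$ for all $j<N$, then $Y_N\le\epsilon$.
\end{proposition}

\begin{proof}
Put $Y=\epsilon+Y_N$ and $\mathsf N=N!(2r)^{-2N}$. Let $u_{>\xi}$ be the part of $u$ with $P$-spectrum above $\xi$. Taking $j=\min(\lfloor r\xi\rfloor,N-1)$ in the hypothesis gives
\begin{equation}\label{tail}
\|u_{>\xi}\|_{L^2}\le L^C\epsilon\,e^{-r\xi},\qquad0\le\xi\le N/r .
\end{equation}
Let $\rho_0$ be either $r$ or $\sqrt r$, and let $\rho_i=\rho_0(1+1/N)^{-i}$. Write $u=\sum_{i\ge0}u_i$, where $u_0$ has spectrum in $[0,N/\rho_0]$ and $u_i$ has spectrum in $(N/\rho_{i-1},N/\rho_i]$. Set $n_i=(r/\rho_i)^N|u_i|_{2,\rho_i}$. By lemma \ref{band},
\begin{equation}\label{ni}
\sum_{i\ge1}n_i^2\le L^CY_N^2,\qquad n_0\le L^C\epsilon\Big(\frac r{\rho_0}\,e^{1-r/\rho_0}\Big)^N .
\end{equation}
For the second inequality we have split $u_0$ into bands of unit width and used (\ref{tail}). If $i_1\ge i_2\ge\dots\ge i_m$ and $m\ge2$, then (\ref{multi}) with $\rho'=\rho_{i_1}$ and $\rho=\rho_{i_2}$ gives
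\begin{equation}\label{pieces}
|T_m(u_{i_1},\dots,u_{i_m})|\le N^{Cm}\,\mathsf N\,(1+1/N)^{i_2-i_1}\,n_{i_1}n_{i_2}\prod_{k\ge3}|u_{i_k}|_{\infty,\rho_{i_k}} .
\end{equation}

\emph{The terms with $m\ge3$.} Take $\rho_0=r$. Lemma \ref{band}, (\ref{tail}) and the bound on $Y_{N-1}$ give
\[
\sum_i|u_i|_{\infty,\rho_i}\le L^C\epsilon\sum_i(\rho_i/r)^{N-1-n/2}\le L^C\epsilon .
\]
In particular (\ref{taylor}) converges. Summing (\ref{pieces}), with Schur's test in $(i_1,i_2)$, we get
\[
\sum_{m\ge3}|T_m(u,\dots,u)|\le\mathsf N\,Y^2\sum_{m\ge3}m^2L^{Cm}\epsilon^{m-2}\le L^C\mathsf N\,\epsilon Y^2 .
\]

\emph{The terms with $m\le2$.} Take $\rho_0=\sqrt r$, so that $n_0\le L^C\epsilon\Theta^N$, and let $u'=u-u_0$. By (\ref{pieces}),
\[
|T_2(u,u)-T_2(u',u')|\le L^C\mathsf N\,\Theta^NY .
\]
By (\ref{multi}) with $\rho\to1$ we have $|T_1(u_i)|\le L^C\mathsf Nr^N\rho_in_i$, and so $|T_1(u)|\le L^C\mathsf Nr^NY$. Both $a_N(H)$ and $a_N(H_0)$ are at most $L^C\mathsf Nr^{2N}$ in modulus. Since $r\le\sqrt r\le\Theta$, it follows from (\ref{taylor}) that
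\[
|T_2(u',u')|\le L^C\mathsf N\big(\Theta^N(1+Y)+\epsilon Y^2\big).
\]

Now apply proposition \ref{lower} to $u'=(h',p')$. The function $\D h=\D G-\D G_0$ is holomorphic and bounded on $M_1$. Cauchy's inequality, applied to it and to $u_0$, gives
\[
\frac{r^N}{N!}\|X^{N-1}\D h'\|\le L^C(r^N+n_0)\le L^C\Theta^N .
\]
As the spectrum of $u'$ lies above $N/\sqrt r$,
\[
N^N\big(\|h'\|_{H^1}+\|p'\|\big)\le L^Cr^{N/2}\|u'\|_N .
\]
Lastly, (\ref{tail}) gives $r^N\|u_0\|_N/N!\le L^C\Theta^N$. Altogether,
\[
Y_N^2\le L^C\big(\Theta^N(1+Y^2)+\epsilon Y^2\big)\le L^C(\epsilon^3+\epsilon Y_N^2).
\]
If $C_*$ is large this implies $Y_N\le\epsilon$.
\end{proof}

This induction has to stop at $N=L$. At that point we absorb the part of $u$ that has been controlled into the background. Doing so costs very little radius and leaves an exponentially small error.

\begin{lemma}\label{renew}
Suppose that $L$ is large and that $Y_j\le\epsilon$ for all $j\le L$. Then there is a pair $H_1$ on $\mathcal U$, real on $M$, with the following properties.
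\begin{enumerate}
\item $\|H_1-H_0\|_{C^{\nu+1}}\le L^{-3}$.
\item $H_1$ is holomorphic on its own tube of radius $r(1-3/L)$.
\item $\|H-H_1\|_{H^j(M)}\le L^{C(j+1)}e^{-L}$ for $j\le L$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $v=u-u_{>L/r}$. By (\ref{tail}) and lemma \ref{band}, $v$ is holomorphic and bounded by $L^C\epsilon$ on $M_r$. Let $\chi(\varrho)$ be a cutoff equal to $1$ for $\varrho\le r(1-2/L)$ and to $0$ for $\varrho\ge r(1-1/L)$, and put $H_1=H_0+\chi v$. Cauchy's inequalities give (1) if $C_*$ is large. The function $\varrho$ then changes by $O(L^{-3})$, which is less than $r/L$, and this gives (2).

On $M$ we have $H-H_1=u_{>L/r}$. The bound on $Y_L$ gives $\|u_{>L/r}\|_j\le L^C(L/r)^je^{-L}$. So (3) follows from the estimate $\|f\|_{H^j}\le(Cj)^j(\|P^jf\|+\|f\|)$ for elliptic operators with analytic coefficients \cite{KN}.
\end{proof}

\begin{proof}[Proof of theorem \ref{main}]
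Necessity was proved in \S4. For the converse, let $\ell_0$ be a large integer. Before dilating, expand $H$ in eigenfunctions of $\Delta_{\bar g}$, and let $H_0$ be the sum of the terms with eigenvalue at most $\ell_0$. A normalized eigenfunction with eigenvalue $\lambda^2\ge1$ is holomorphic, and bounded by $C\lambda^C$, within distance $c/\lambda$ of $M$. Since $H$ is smooth, its coefficients decrease rapidly. So $H_0$ is holomorphic within distance $c\ell_0^{-1/2}$ of $M$, and each of its derivatives is bounded there independently of $\ell_0$. Also $H-H_0=O(\ell_0^{-\infty})$ in $C^\infty(M)$. After dilating by $\ell_0$, the pair $H_0$ is a background, and it satisfies (\ref{flat}) with $\eta/2$ in place of $\eta$.

Put
\[
L_0=\ell_0^{n+1},\quad r_0=\frac1{L_0},\qquad L_k=L_{k-1}^{n+2},\quad r_k=1-\frac1{\log L_k}\quad(k\ge1).
\]
We will construct backgrounds $H_k$ such that, with the parameters $(L_k,r_k)$,
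\begin{equation}\label{claim}
Y_j\le L_k^{-C_*}\qquad\text{for all }j\le L_k .
\end{equation}
For $k=0$, the condition $\Theta^N\le\epsilon^3$ holds for $N\ge7C_*$. For $j\le\max(N_0,7C_*)$, (\ref{claim}) holds because $H-H_0=O(\ell_0^{-\infty})$. Proposition \ref{step} gives the remaining values of $j$.

Given $H_k$, let $H_{k+1}$ be the pair provided by lemma \ref{renew}, and dilate by the inverse of $r_k(1-3/L_k)$. Dilation does not increase the left side of (\ref{flat}), and $C\sum L_k^{-3}<\eta/2$. So $H_{k+1}$ is a background. Since $\sum_{k\ge1}1/\log L_k$ is small, the total dilation never exceeds $2\ell_0L_0$. In particular (\ref{Lr}) holds at every stage.

With the parameters $(L_{k+1},r_{k+1})$, the condition $\Theta^N\le\epsilon^3$ holds for $N\ge24C_*\log^3L_{k+1}$. For $j$ below this threshold, part (3) of lemma \ref{renew} and the analyticity of $H_{k+1}$ give
\[
Y_j\le L_k^{C(j+1)}e^{-L_k}\le L_{k+1}^{-C_*},
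\]
provided $\ell_0$ was chosen large. Proposition \ref{step} now gives (\ref{claim}) for $k+1$.

Because the total dilation is bounded, the $H_k$ are holomorphic and uniformly bounded on one fixed complex neighborhood of the original manifold. They converge to $H$ in $L^2(M)$. By Montel's theorem $H$ is analytic, and hence so are $g$ and $V$.
\end{proof}

\section{Applications to inverse spectral problems}

Suppose an inverse spectral theorem on closed manifolds assumes that two isospectral metrics or potentials are both analytic, as in \cite{ERT} or \cite{Ze}. By theorem \ref{main}, it is enough to assume that one is analytic and the other is smooth. Another consequence is a unique continuation property for isospectral sets.

\begin{theorem}\label{uc}
Let $(g,V)$ be analytic on $M$, let $(g',V')$ be smooth on a closed manifold $M'$, and suppose that $\Delta_g+V$ and $\Delta_{g'}+V'$ are isospectral.
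\begin{enumerate}
\item If $(M',g')=(M,g)$ and $V'-V$ vanishes to infinite order at one point, then $V'=V$.
\item If $M$ and $M'$ are simply connected and the two pairs have the same Taylor series in normal coordinates at one point of each, then there is an isometry of $M$ onto $M'$ carrying $V$ to $V'$.
\end{enumerate}
\end{theorem}

\begin{proof}
By theorem \ref{main}, $(g',V')$ is analytic in the normal coordinates of $g'$. This gives (1). In (2) it gives a local isometry which matches the potentials. A local isometry between complete simply connected analytic Riemannian manifolds extends to a global one.
\end{proof}

Now let $M$ be a compact toric manifold with an analytic toric K\"ahler metric, for instance the canonical one. Let $\mathcal P$ be the interior of its moment polytope. For $\alpha$ in the dual of the Lie algebra of the torus, let $W(x,\alpha)$ be the squared length of $\alpha$ in the metric dual to that of the orbit over $x\in\mathcal P$. We will call $\alpha$ \emph{regular} if it annihilates none of the normals to the facets, in which case $W(\cdot,\alpha)$ is proper on $\mathcal P$. If $V$ is an invariant potential, then by \cite{DGS} and \cite[Theorem 2.1]{GW} the semi-classical equivariant spectrum of $\hbar^2\Delta+V$ determines, for regular $\alpha$, the number
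\[
c_V(\alpha)=\min_{x\in\mathcal P}\big(V(x)+W(x,\alpha)\big).
\]
In \cite[\S5]{GW} invariants of this kind are used to determine $V$ near one point. We obtain a conclusion on all of $M$.

\begin{theorem}
Let $V$ be an analytic invariant potential. Suppose that for some regular $\alpha_0$ the function $V+W(\cdot,\alpha_0)$ attains its minimum at a single point $x_0$, that this minimum is non-degenerate, and that the matrix $[\partial^2W/\partial x_i\partial\alpha_j]$ is invertible at $(x_0,\alpha_0)$. Then there is an $\varepsilon>0$ such that $V$ is the only smooth invariant potential $V'$ with $\sup|V'-V|<\varepsilon$ which has the same semi-classical equivariant spectrum.
\end{theorem}

\begin{proof}
We begin with the Legendre transform argument of \cite{GW}. Choose a neighborhood $\mathcal O$ of $x_0$ on which $\partial_\alpha W(\cdot,\alpha)$ is injective for all $\alpha$ near $\alpha_0$. The minimum point, $x(\alpha)$, of $V+W(\cdot,\alpha)$ defines a local diffeomorphism at $\alpha_0$, and $c_V$ is smooth there.

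If $\varepsilon$ is small and $\alpha$ is near $\alpha_0$, any minimum point $x'$ of $V'+W(\cdot,\alpha)$ lies in $\mathcal O$. Since $c_{V'}=c_V$, the function $V'(x')+W(x',\cdot)-c_V$ is non-negative and vanishes at $\alpha$. Hence
\[
\partial_\alpha W(x',\alpha)=dc_V(\alpha)=\partial_\alpha W(x(\alpha),\alpha).
\]
So $x'=x(\alpha)$ and $V'(x')=V(x')$. Thus $V'=V$ on an open set. Theorem \ref{uc}, applied for one value of $\hbar$, shows that $V'=V$ everywhere.
\end{proof}

Lastly, consider the situation of \cite[\S6]{GW}. A metric on a closed manifold, a connection on a circle bundle over it and a function giving the lengths of the fibers define an invariant metric on the total space. The spectra of the induced operators on all the powers of the associated line bundle together make up the spectrum of this metric. Killing fields of analytic metrics are analytic. So by theorem \ref{main} these spectra determine whether the metric on the base, the connection and the length function are all analytic.

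\end{document}
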